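\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}

\newcommand{\ZZ}{\mathbb Z}
\newcommand{\RR}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\PP}{\mathbb P^1}
\newcommand{\cF}{\mathcal F}
\newcommand{\cE}{\mathcal E}
\newcommand{\cH}{\mathcal H}
\newcommand{\dPI}{${\rm dP}_{\rm I}$}
\newcommand{\dPII}{${\rm dP}_{\rm II}$}
\newcommand{\dPV}{${\rm dP}_{\rm V}$}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dist}{dist}

\begin{document}
\begin{center}
Claude\\
Autonomous unpublished manuscript
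\end{center}

\noindent
{\bf Discrete Painlev\'e equations, Fractional Schlesinger Transformations and
$N$-recurrences for complex $N$ -- meromorphic solutions of finite order}

\vspace{5mm}

\begin{quote}
\small
Ablowitz, Halburd and Herbst proposed that a difference equation has the
Painlev\'e property when it has sufficiently many meromorphic solutions of
finite order. We prove that discrete Painlev\'e equations do have this property.
For \dPI, \dPII\ and the equation \dPV\ which governs averages over $U(N)$, a
meromorphic solution of order at most two passes through almost every initial
point, and for \dPI\ through every initial point. This follows from a theorem on
linear systems of any rank: under a transversality condition, the iterates of an
elementary Schlesinger transformation can be interpolated to complex iteration
number $s$ by a Riemann-Hilbert problem on a single arc, and the result is
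meromorphic in $s$ with Nevanlinna characteristic $O(R^2\log^3R)$. The theorem
applies to an equation on each of the nine additive surfaces of Sakai that carry
discrete dynamics. It also applies to the $N$-recurrences for regular
semi-classical weights on the unit circle, including that for the diagonal
correlations of the Ising model. The same estimate bounds the order of
continuous isomonodromic deformations, such as the second Painlev\'e hierarchy.
\end{quote}

\tableofcontents

\section{Introduction}

For a weight $w$ on the unit circle with Fourier coefficients $w_l$, let
\begin{equation}\label{avg}
 I_N=\Big\langle\prod_{l=1}^Nw(\zeta_l)\Big\rangle_{U(N)}
    =\det[w_{j-k}]_{j,k=1,\dots,N}.
\end{equation}
When $w$ is regular semi-classical, so that $w'/w$ is rational with simple poles,
Forrester and Witte \cite{FW} obtained nonlinear recurrences in $N$ which
determine $I_N$. The case of three finite singular points includes the gap
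probability of the circular unitary ensemble, the density matrix of the
impenetrable Bose gas and the diagonal correlations of the Ising model. There the
recurrences reduce to the discrete Painlev\'e equation \dPV, of surface type
$D_4^{(1)}$ in the classification of Sakai \cite{Sa}. With a complex variable $z$
in place of $N$ it reads
\begin{equation}\label{dP5}
\begin{split}
 g(z+1)g(z)&=t\,\frac{(f(z)+z+1-\alpha_2)(f(z)+z+1-\alpha_0-\alpha_2)}
                     {f(z)(f(z)+\alpha_3)},\\
 f(z)+f(z-1)&=-\alpha_3+\frac{\alpha_1+z}{g(z)-1}+\frac{(\alpha_4+z)t}{g(z)-t},
\end{split}
\end{equation}
where $\alpha_0+\alpha_1+2\alpha_2+\alpha_3+\alpha_4=1$. Matrix averages also give
rise to the two best known members of the family, \dPI\ and \dPII,
\begin{gather}
 u(z+1)+u(z)+u(z-1)=\frac{z}{u(z)}+t,\label{dP1}\\
 t\big(r(z+1)+r(z-1)\big)\big(1-r(z)^2\big)=c-z\,r(z).\label{dP2}
\end{gather}

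The Painlev\'e differential equations are singled out by the behaviour of their
solutions in the complex plane, and one would like the same to be true of
(\ref{dP5})--(\ref{dP2}). Meromorphy alone does not suffice, since
non-integrable difference equations can have meromorphic solutions as well.
Ablowitz, Halburd and Herbst \cite{AHH} therefore proposed, as the Painlev\'e
property for difference equations, the existence of sufficiently many meromorphic
solutions \emph{of finite order}. Here the order of $u$ is
$\limsup_{R\to\infty}\log T(R,u)/\log R$, with $T$ the Nevanlinna characteristic.

One half of this proposal is well established. Halburd and Korhonen \cite{HK}
considered equations $u(z+1)+u(z-1)=F(z,u(z))$, with $F$ rational in $u$, that
have a finite order solution growing faster than the coefficients. They proved
that either this solution satisfies a first order Riccati equation, or the
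equation reduces to one in a short list of linear, linearisable and discrete
Painlev\'e equations, among them (\ref{dP1}) and (\ref{dP2}).

The other half asks whether the discrete Painlev\'e equations actually possess
such solutions; see the review \cite{HKr}. Elliptic functions supply them in the
autonomous limit. Otherwise the known examples are the rational and Riccati
solutions, which require special parameters and special initial data. Shimomura
\cite{Sh} constructed meromorphic solutions with prescribed asymptotics in a
domain containing the positive real axis. To our knowledge the existence of
finite order solutions with general initial data has remained open for every
non-autonomous discrete Painlev\'e equation with rational coefficients. Our
objective is to establish it.

Let $\cF$ denote the field of meromorphic functions on $\CC$ with
\begin{equation}\label{classF}
 T(R,u)=O(R^2\log^3R),\qquad R\to\infty .
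\end{equation}
Its members have order at most two. It contains the rational functions and is
invariant under $z\mapsto z_0\pm z$.

\begin{theorem}\label{main}
\begin{enumerate}
\item[(i)] For all $t,z_0,u_{-1}\in\CC$ and $u_0\ne0$, equation $(\ref{dP1})$ has
a solution $u\in\cF$ with $u(z_0-1)=u_{-1}$ and $u(z_0)=u_0$.
\item[(ii)] Let $t\ne0$ and $z_0\pm c\notin\ZZ$. For all $r_0\in\CC$ and
$r_1\neq\pm1$, equation $(\ref{dP2})$ has a solution $r\in\cF$ with $r(z_0)=r_0$
and $r(z_0+1)=r_1$.
\item[(iii)] Let $t\ne0,1$ and $\alpha_1+z_0,\ \alpha_4+z_0\notin\ZZ$. For almost
all $(f_0,g_0)\in\CC^2$, the system $(\ref{dP5})$ has a solution $f,g\in\cF$ with
$f(z_0)=f_0$ and $g(z_0)=g_0$.
\end{enumerate}
These solutions are transcendental: always in {\rm(i)}, with at most one
exception for given $t,c$ in {\rm(ii)}, and for almost all initial data in
{\rm(iii)}.
\end{theorem}

The conditions on $z_0$ exclude only countably many base points, so the theorem
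covers all values of the parameters. It is a consequence of
Theorem~\ref{general}, which concerns linear systems of any rank with any number
of regular or irregular poles.

There are two ingredients in the proof. The first is an interpolation of the
Schlesinger transformations of Jimbo and Miwa \cite{JM}. We cut the sphere along
an arc joining the two poles whose exponents are to be shifted, and reglue the
solutions by $e^{2\pi isP}$, where $P$ is a suitable flat projector. This shifts
the exponents by $\pm s$. The gluing is entire and periodic in $s$, and
periodicity yields the difference equation. The construction is an analogue for
arcs of the twist flows of Goldman \cite{Go}.

The second ingredient is a quantitative form of the theorem of Miwa \cite{Mi} and
Malgrange \cite{Ma} that the inverse monodromy problem has a meromorphic
solution. We follow the finiteness argument of Cartan and Serre \cite{CS}: a
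solution is reproduced from its own values by an operator $K(s)$ built from
Cauchy integrals. The norm of $K(s)$ is roughly $e^{|s|}$, but its singular
values decay almost exponentially, so its determinant is roughly $e^{|s|^2}$.
Bounding a determinant in this way is familiar from the counting of scattering
poles \cite{Zw}. Fredholm determinant formulae for isomonodromic
$\tau$-functions, of a more explicit kind, are given in \cite{GL,CGL}, and for a
$q$-difference equation in \cite{DR}. We do not use them.

We prove only upper bounds. We expect the order to be exactly two for generic
initial data, as it is in the autonomous limit, but this is not shown here. The
multiplicative and elliptic equations of \cite{Sa} are not treated.

In Section 2 we formulate the Riemann-Hilbert problem and state the general
theorem. Section 3 contains the growth estimate which proves it.
Theorem~\ref{main} is deduced in Section 4, where the other additive equations
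are also discussed. Section 5 gives the applications to the averages (\ref{avg})
and to continuous deformations.

\section{Fractional Schlesinger Transformations and Riemann-Hilbert Problem}

\subsection{Schlesinger transformations}
Consider the system
\begin{equation}\label{sys}
 \frac{dY}{d\zeta}=A(\zeta)Y
\end{equation}
on $\PP$, with $A$ a rational $n\times n$ matrix. Near a pole we use a M\"obius
coordinate $x$ centred there, scaled so that the disc $|x|\le1$ is small. We
shall move exponents at poles of the following two types.

\begin{enumerate}
\item[(F)] A simple pole with diagonalisable residue, no two of whose eigenvalues
differ by a non-zero integer. There is a fundamental solution $Y=H(x)x^{\Theta}$,
with $\Theta$ diagonal and $H$ holomorphic and invertible. We put $T=0$.
\item[(I)] A pole of order $d+1\ge2$ whose leading coefficient has distinct
eigenvalues. By the classical theory \cite{Wa,JMU}, the punctured disc is covered
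by finitely many sectors carrying fundamental solutions
$H_l(x)x^\Theta e^{T(x)}$. Here $\Theta$ and $T$ are diagonal, $T$ is a
polynomial of degree $d$ in $1/x$, and the $H_l$ have a common asymptotic power
series with invertible constant term. After narrowing the overlaps of consecutive
sectors, we have on them
\begin{equation}\label{stokes}
 H_{l+1}=H_l(I+N_l),\qquad N_l\ \text{nilpotent},\qquad
 N_l=O\big(e^{-c_0|x|^{-d}}\big),
\end{equation}
with $c_0>0$. We choose a \emph{switching ray} inside each overlap, let $H$ be
the resulting piecewise holomorphic function, and put $Y=Hx^\Theta e^T$.
\end{enumerate}
The diagonal entries of $\Theta$ are the \emph{exponents}.

Let $a$ and $b$ be poles of these types. We allow $a=b$ if the type is (I). All
other poles are arbitrary. Choose sets $I_a,I_b\subset\{1,\dots,n\}$ of the same
size $m$, disjoint if $a=b$. At a pole of type (F), indices with equal exponents
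must be all inside or all outside the set. Let $E_a,E_b$ be the corresponding
diagonal projectors, and put
\[
 E=E_a\ \text{ at } a,\qquad E=-E_b\ \text{ at } b,\qquad
 E=E_a-E_b\ \text{ if } a=b .
\]

\begin{definition}[\cite{JM}]
A \emph{Schlesinger multiplier} is a rational matrix $M(\zeta)$, holomorphic and
invertible away from $a,b$, such that $MHx^{-E}$ and its inverse are bounded near
$a$ and $b$. The \emph{Schlesinger transform} of $A$ is $M'M^{-1}+MAM^{-1}$.
\end{definition}

The transform has exponents $\Theta+E$. By Liouville's theorem $M$ is unique up
to a constant left factor, so the transform is unique up to constant conjugation.

\subsection{The Riemann-Hilbert problem}
Let $\gamma$ be a smooth simple arc from $a$ to $b$, or a simple loop if $a=b$,
which avoids the other poles. We assume that it meets the unit discs at $a$ and
$b$ only in one radius for each end. At an end of type (I) we require:
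\begin{itemize}
\item $\gamma$ is not a switching ray, and the leading terms of $T_1,\dots,T_n$
have distinct real parts on it;
\item at the initial end, $I_a$ labels the $m$ smallest of the $|e^{T_i}|$ along
$\gamma$;
\item at the final end, $I_b$ labels the $m$ largest.
\end{itemize}
Let $V_a$ be spanned by the columns of $Y$ at the initial end with indices in
$I_a$. Let $V_b$ be spanned by the columns of $Y$ at the final end with indices
not in $I_b$. Continue both spaces of solutions along $\gamma$. Our hypothesis is
the transversality condition
\begin{equation}\label{T}
 V_a\cap V_b=\{0\}.
\end{equation}

Let $P(\zeta)$ be the projector onto $V_a$ along $V_b$. It is holomorphic near the
interior of $\gamma$, and $p=Y^{-1}PY$ is constant for any fundamental solution.
For the local solutions at the two ends,
\begin{equation}\label{tri}
 p=E_a+E_a\,p\,(I-E_a)\quad\text{at }a,\qquad
 p=E_b+(I-E_b)\,p\,E_b\quad\text{at }b .
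\end{equation}
For $s\in\CC$ put $\lambda=e^{2\pi is}$ and $\lambda^P=I+(\lambda-1)P$.

We next define a local model $\Phi(x,s)$ at each end. Powers of $x$ are cut along
$\gamma$. If $a=b$, then $x^{sE}$ means $x^{sE_a}x^{-sE_b}$, the two factors being
cut along the initial and the final radius respectively.

At an end of type (F) rotate $x$ so that $\gamma$ is the ray $\arg x=0$, take
$0<\arg x<2\pi$, and compute $p$ on the side $\arg x=0$. Put
$Q(s)=\lambda^{\pm p}e^{2\pi i\Theta}$, with the sign $+$ at $a$ and $-$ at $b$.
By (\ref{tri}), $Q(s)$ is $e^{2\pi i(\Theta+sE)}$ plus a single off-diagonal
block, which is divisible by $\lambda-1$. Hence
\begin{equation}\label{Cs}
 Q(s)=C(s)^{-1}e^{2\pi i(\Theta+sE)}C(s),
\end{equation}
where $C(s)-I$ is a single off-diagonal block. Its entries are those of the block
of $Q(s)$, divided by differences of eigenvalues of $Q(s)$. Thus $C(s+1)=C(s)$
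and $C(0)=I$. The poles of $C$ are simple and lie in the \emph{resonant set}
$\cE$ of those $s$ for which, at an end of type (F), a shifted exponent is
congruent modulo $\ZZ$ to an unshifted one. This set is a finite union of
translates of $\ZZ$, and $0\notin\cE$. We set
\begin{equation}\label{Phi}
 \Phi=x^{\Theta+sE}C(s)Y^{-1}\quad\text{in case (F)},\qquad
 \Phi=x^{sE}H^{-1}\quad\text{in case (I)} .
\end{equation}
In both cases
\begin{equation}\label{Phishift}
 \Phi(x,0)=H^{-1},\qquad \Phi(x,s+1)=x^E\Phi(x,s).
\end{equation}

Fix a point $\zeta_*$ off $\gamma$ and outside the unit discs at $a,b$. For
$s\notin\cE$ the \emph{Riemann-Hilbert problem} is to find an $n\times n$ matrix
$G(\zeta,s)$ such that
\begin{enumerate}
\item $G$ is holomorphic on $\PP\setminus\gamma$ and $G(\zeta_*,s)=I$;
\item on the interior of $\gamma$ it has continuous boundary values from the left
($+$) and right ($-$), with
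\begin{equation}\label{jump}
 G_-=G_+\lambda^{P};
\end{equation}
\item $h=G\Phi^{-1}$ is bounded near $a$ and $b$.
\end{enumerate}
For $s=0$ the solution is $G=I$. More generally, if the first $k$ Schlesinger
transforms of $A$ exist, the normalised product of their multipliers solves the
problem at $s=k$.

\begin{lemma}\label{local}
At an end of type {\rm(F)}, the jump condition $(\ref{jump})$ says that $h$ has no
jump. At an end of type {\rm(I)}, $h$ has jumps
\begin{equation}\label{hjump}
 h_-=h_+\big(I+N(x,s)\big)
\end{equation}
on the switching rays and on $\gamma$. Each $N$ is nilpotent, entire in $s$, and
holomorphic in a sector about its ray. There are constants $C,c_1>0$ such that in
this sector, for $|s|\le R$ and $R\ge2$,
\begin{equation}\label{Nbound}
 \|N(x,s)\|\le\exp\big(C\Lambda-c_1|x|^{-d}\big),\qquad \Lambda=R\log R .
\end{equation}
\end{lemma}

\begin{proof}
In case (F), condition (\ref{jump}) says that $GY$ is multiplied on the right by
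$Q(s)$ as $\arg x$ goes from $0$ to $2\pi$. By (\ref{Cs}) the same is true of
$x^{\Theta+sE}C(s)$.

In case (I) we have $h=GHx^{-sE}$. On a switching ray, oriented so that $H_l$ is
on its left, $N=x^{sE}N_lx^{-sE}$. Near the initial radius,
$H^{-1}PH=x^\Theta e^Tp\,e^{-T}x^{-\Theta}=E_a+N_0$. By (\ref{tri}) and the choice
of $I_a$, the matrix $N_0$ is a single off-diagonal block and is exponentially
small. Since $(x^{sE})_-=\lambda^{E_a}(x^{sE})_+$, we obtain (\ref{hjump}) with
$N=(\lambda-1)x^{sE}N_0x^{-sE}\lambda^{-E_a}$. The final radius is treated in the
same way, using the second relation in (\ref{tri}). In every case
\[
 \log\|N\|\le CR\big(1+\log|x|^{-1}\big)-2c_1|x|^{-d},
\]
and $CR\log y-c_1y^d\le C'R\log R$ for $y\ge1$.
\end{proof}

\begin{proposition}\label{props}
Let $s\notin\cE$ and let $G$ solve the Riemann-Hilbert problem. Then $G$ is
invertible and is the only solution. The matrix
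\begin{equation}\label{As}
 A_s=G'G^{-1}+GAG^{-1}
\end{equation}
is rational in $\zeta$. Away from $a,b$ it is locally gauge equivalent to $A$ by a
holomorphic invertible matrix. At $a$ and $b$ it has poles of the same type as
$A$, with the same $T$ and with exponents $\Theta+sE$. If the problem is also
solvable at $s+1$, then $A_{s+1}$ is the Schlesinger transform of $A_s$.
\end{proposition}

\begin{proof}
Let $\omega$ be a scalar function with $\omega_-=\lambda\omega_+$ on $\gamma$. If
$a\neq b$ take $\omega=((\zeta-a)/(\zeta-b))^s$, in a coordinate in which $a,b$
are finite. If $a=b$ take $\omega$ constant on each side of the loop. Then
$\omega^{-m}\det G$ has no jump and is bounded near $a,b$, so it is a non-zero
constant. Therefore $G$ is invertible and $h^{-1}$ is bounded. The quotient of two
solutions is then bounded and holomorphic, hence equal to $I$.

For a solution $Y$ near $\gamma$ we have $G_-Y=G_+Y\lambda^p$ with $p$ constant, so
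$A_s$ has no jump. At an end of type (F), $GY=hx^{\Theta+sE}C(s)$ with $h$
holomorphic and invertible. At an end of type (I), $GY=hx^{\Theta+sE}e^T$. By
(\ref{hjump}) the pieces of $h$ extend to overlapping sectors, where they are
bounded and differ by exponentially small terms. By Cauchy's formula they have a
common asymptotic power series. This gives the stated local forms, and shows that
$A_s$ is rational.

Finally $M=G(\zeta,s+1)G(\zeta,s)^{-1}$ has no jump, because $\lambda$ is periodic.
By (\ref{Phishift}) it satisfies $Mh(x,s)x^{-E}=h(x,s+1)$ near $a,b$. Since
$h(x,s)$ plays the role of $H$ for $A_s$, $M$ is the Schlesinger multiplier.
\end{proof}

\begin{lemma}\label{open}
The set of $s\notin\cE$ for which the problem is solvable is open, and $G$ is
holomorphic in $s$ on it.
\end{lemma}

\begin{proof}
Put $Z=G$ outside the unit discs at $a,b$, and $Z=h$ inside. The problem becomes
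one for a bounded matrix $Z$, with jumps on the unit circles, on the part of
$\gamma$ outside the discs, and on the rays of Lemma~\ref{local}. The jump matrix
is holomorphic in $s$ with values in $L^\infty$.

If there is a solution at $s_1$, then for $s$ near $s_1$ the problem for
$Z(\zeta,s)Z(\zeta,s_1)^{-1}$ has a jump uniformly close to $I$. By the small norm
theorem \cite[Chapter 8]{FIKN} it has an $L^2$ solution, holomorphic in $s$. This
solution is bounded at the junctions of the contour, since there the jumps are
analytic and their cyclic product is $I$. It is bounded at an end of type (I),
since there it is a Cauchy integral of exponentially small densities over rays
which may be rotated.
\end{proof}

We can now state the general result.

\begin{theorem}\label{general}
Assume the transversality condition $(\ref{T})$. Then the Riemann-Hilbert problem
is solvable for all $s$ outside a discrete subset of $\CC\setminus\{0\}$. As
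functions of $s$, the entries of $G(\zeta,s)$ for fixed $\zeta\notin\gamma$, and
the coefficients of the rational function $A_s(\zeta)$, belong to $\cF$. Moreover
$A_0=A$, and $A_{s+1}$ is the Schlesinger transform of $A_s$ for all $s$ outside a
discrete set.
\end{theorem}

\section{Growth in the Exponent}

In this section we prove Theorem~\ref{general}. Constants $C$ may change from line
to line, but do not depend on $s$ or $R$. Fix a small $\delta>0$. We call a
quantity \emph{moderate} if its norm is at most $e^{C\Lambda}$ whenever
\begin{equation}\label{range}
 |s|\le R,\qquad \dist(s,\cE)\ge\delta .
\end{equation}
A row vector $g(\zeta)$ is a \emph{section} if it is holomorphic off $\gamma$, has
the jump (\ref{jump}), and $g\Phi^{-1}$ is bounded near $a,b$. The rows of $G$ are
sections.

\subsection{Reproducing formulae}
We use finitely many \emph{charts} $\alpha$, of three kinds. Each has a contour
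$\Gamma_\alpha$, an open set $W_\alpha$, and a local function $f_\alpha$, which is
$g$ multiplied by an explicit matrix. A formula recovers $f_\alpha$ on $W_\alpha$
from its values on $\Gamma_\alpha$.

\emph{Regular charts.} Take a closed coordinate disc which does not contain $a$ or
$b$. If it misses $\gamma$, put $f_\alpha=g$. Otherwise take it so small that it
contains no pole and $\gamma$ cuts it in two, and put $f_\alpha=g$ on the left and
$f_\alpha=g\lambda^{-P}$ on the right. Then $f_\alpha$ is holomorphic. We take for
$\Gamma_\alpha$ the boundary circle, for $W_\alpha$ the concentric disc of half the
radius, and use Cauchy's formula.

\emph{One chart at each end of type} (F). Put $f_\alpha=gY$ on the slit disc,
$\Gamma_\alpha=\{|x|=1\}$ and $W_\alpha=\{0<|x|<\frac12\}$. Let $\theta$ run over the
distinct diagonal entries of $\Theta+sE$, each an affine function of $s$. Let
$\Pi_\theta(s)$ be the spectral projector of $Q(s)$ for the eigenvalue
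$e^{2\pi i\theta}$. As $f_\alpha=hx^{\Theta+sE}C(s)$ with $h$ holomorphic, each
$x^{-\theta}f_\alpha\Pi_\theta$ is holomorphic on the disc. Its Taylor series gives
\begin{equation}\label{repF}
\begin{gathered}
 f_\alpha(x)=\sum_\theta\sum_{l\ge0}x^{\theta+l}\,
    \widehat f_\alpha(\theta+l)\,\Pi_\theta(s),\\
 \widehat f_\alpha(\nu)=\frac1{2\pi}\int_0^{2\pi}
    f_\alpha(e^{i\varphi})e^{-i\nu\varphi}\,d\varphi .
\end{gathered}
\end{equation}

\emph{Two charts at each end of type} (I). For the first put
$f_\alpha=g\Phi^{-1}$. The contour consists of the unit circle and the radii $\ell$
of Lemma~\ref{local}, on which we use the boundary value $f_{\alpha+}$. Since
$f_\alpha$ is bounded,
\begin{equation}\label{repI}
 f_\alpha(x)=\frac1{2\pi i}\oint_{|\xi|=1}\frac{f_\alpha(\xi)\,d\xi}{\xi-x}
 -\frac1{2\pi i}\sum_\ell\int_\ell\frac{f_{\alpha+}(\xi)N(\xi,s)\,d\xi}{\xi-x}.
\end{equation}
Let $W_\alpha$ be the set of $x$ with $0<|x|<\frac12$ whose angular distance from
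every $\ell$ exceeds a small fixed $\epsilon$. The second chart is obtained by
turning every $\ell$ through the angle $3\epsilon$. This multiplies $f_\alpha$ by
$(I+N)^{\pm1}$ in the wedges swept out, and (\ref{repI}) holds with the new radii.
The two sets $W_\alpha$ cover the punctured disc $0<|x|<\frac12$, and each contains
the part of the other chart's radii lying in that disc.

By compactness we may choose finitely many regular charts so that the $W_\alpha$
cover $\PP\setminus\{a,b\}$. Let $\cH=\bigoplus_\alpha L^2(\Gamma_\alpha;\CC^n)$.
For an \emph{arbitrary} $f\in\cH$, the formula of chart $\alpha$ defines a function
on $W_\alpha$. Undoing the multiplication which produced $f_\alpha$ from $g$, we
obtain a function $g_\alpha[f]$. It has two properties, both immediate from the
formulae.
\begin{enumerate}
\item[(P1)] If $f$ is the collection of boundary values of a section $g$, then
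$g_\alpha[f]=g$ on $W_\alpha$.
\item[(P2)] For every $f$, the function $g_\alpha[f]$ satisfies on $W_\alpha$ the
conditions defining a section. Hence if the $g_\alpha[f]$ agree on all overlaps,
they form a section.
\end{enumerate}

Cut each contour $\Gamma_\beta$ into finitely many pieces, each of which is either
relatively compact in some $W_\alpha$, or is a radial segment ending at a pole of
type (I) and lying in $W_\alpha$ for the other chart $\alpha$ at that pole. On such
a piece define $(K(s)f)_\beta$ to be the local function of chart $\beta$ formed
from $g_\alpha[f]$. By (P1), the boundary values of any section satisfy
\begin{equation}\label{fKf}
 f=K(s)f .
\end{equation}

The matrix converting $f_\alpha$ into $f_\beta$ on a piece is entire in $s$ and
moderate. Indeed on a relatively compact piece it is a product of factors
$\lambda^{\pm P}$, $Y^{\pm1}$, $H^{\pm1}$, $x^{\pm sE}$ and $(I+N)^{\pm1}$. On a
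radial segment it is $I$ or $(I+N)^{\pm1}$. Since $N$ is nilpotent, $(I+N)^{-1}$ is
a polynomial in $N$, and (\ref{Nbound}) applies.

\subsection{The operator $K(s)$}
Write $\mu_1\ge\mu_2\ge\cdots$ for the singular values of an operator.

\begin{lemma}\label{sv}
$K(s)$ is holomorphic in $s\notin\cE$ with values in the trace class. It is
moderate, and under $(\ref{range})$ it differs from an operator of rank at most
$Ck\log k$ by at most $e^{C\Lambda}2^{-k/2}$ in norm, for every integer $k\ge2$.
Consequently
\begin{equation}\label{svsum}
 \sum_j\log\big(1+\mu_j(K(s))\big)\le C\Lambda^2\log(2\Lambda) .
\end{equation}
\end{lemma}

\begin{proof}
There are finitely many pieces and the conversion matrices are moderate, so it is
enough to approximate each of the three formulae.

For a Cauchy integral over a circle, evaluated at points within half the radius,
truncate the geometric series after $k$ terms. The rank is at most $nk$ and the
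error is $O(2^{-k})$.

In (\ref{repF}) the point $x$ lies in a compact subset of $W_\alpha$. Thus
$|x^{\theta+l}|\le e^{CR}2^{-l}$ and
$|\widehat f_\alpha(\theta+l)|\le e^{CR}\|f\|$. Also $\|\Pi_\theta(s)\|\le e^{CR}$
under (\ref{range}), by the description of $C(s)$. Discard the terms with
$l\ge k$.

It remains to treat the integrals over $\ell$ in (\ref{repI}). For $\xi\in\ell$ and
$x\in W_\alpha$ we have $|\xi-x|\ge c_2|\xi|$, with $c_2>0$. By (\ref{Nbound}) the
kernel is moderate, and on the part $|\xi|\le c_3/k$ of $\ell$ it is at most
$e^{C\Lambda-k}$ if $c_3$ is small. Discard this part. Cut the rest into $O(\log k)$
segments, each having a point $\xi_0$ with $|\xi-\xi_0|\le\frac12c_2|\xi_0|$
throughout the segment. There
\[
 \frac1{\xi-x}=-\sum_{l\ge0}\frac{(\xi-\xi_0)^l}{(x-\xi_0)^{l+1}},
\]
and truncation after $k$ terms has error $O(k2^{-k})$. The total rank is
$O(k\log k)$.

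These estimates hold locally uniformly off $\cE$, with a constant depending on the
distance to $\cE$. So $K(s)$ is trace class and holomorphic there. Now take $k_0$
to be a large constant times $\Lambda$. The first $Ck_0\log k_0$ singular values
are each at most $e^{C\Lambda}$, and the sum of the remaining ones is bounded. This
gives (\ref{svsum}).
\end{proof}

At a resonance the projectors $\Pi_\theta$ have poles. Their contributions to
(\ref{repF}) cancel except for finitely many terms.

\begin{lemma}\label{res}
At $s_0\in\cE$ the operator $K(s)$ has at most a simple pole, and the rank of its
residue is at most $C(1+|s_0|)$.
\end{lemma}

\begin{proof}
Only (\ref{repF}) has poles. Distinct shifted exponents are incongruent modulo
$\ZZ$, and so are distinct unshifted ones. The exponents which become congruent at
$s_0$ therefore form disjoint pairs $\theta,\theta'$, one shifted and one not. At
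$s_0$ the difference $\theta-\theta'$ is an integer $k$ with $|k|\le|s_0|+C$.

The projectors $\Pi_\theta$ are the conjugates by $C(s)$ of constant diagonal
projectors, and $C(s)-I$ is a single off-diagonal block. It follows that
$\Pi_\theta$ and $\Pi_{\theta'}$ have at most simple poles with opposite residues
$\pm\Pi$, while unpaired projectors are regular. The pair contributes to the
residue of (\ref{repF}) the expression
\[
 \Big(\sum_{l\ge0}x^{\theta+l}\widehat f_\alpha(\theta+l)
     -\sum_{l\ge0}x^{\theta'+l}\widehat f_\alpha(\theta'+l)\Big)\Pi ,
\]
in which only $|k|$ terms survive.
\end{proof}

\subsection{Proof of Theorem~\ref{general}}
Equation (\ref{fKf}) may have solutions which do not come from sections, so we
supplement it by finitely many conditions. The \emph{matching functionals} are the
components of
\[
 f\mapsto g_\alpha[f](\zeta)-g_\beta[f](\zeta),\qquad
 \zeta\in(W_\alpha\cap W_\beta)\setminus\gamma .
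\]
The \emph{normalising functionals} are the components of
$f\mapsto g_\alpha[f](\zeta_*)$, for one chart with $\zeta_*\in W_\alpha$. Each of
these functionals is moderate and is meromorphic in $s$, with at most simple poles
on $\cE$.

Let $\mathcal N=\ker(I-K(0))$, of finite dimension $\kappa$. Suppose that
$f\in\mathcal N$ is annihilated at $s=0$ by all these functionals. By (P2) the
$g_\alpha[f]$ form a section. At $s=0$ a section is bounded and has no jump, so it
is constant, and this constant is zero by the normalisation. Hence $f=K(0)f=0$.

We can therefore select functionals $L_1(s),\dots,L_\kappa(s)$ from our list which
at $s=0$ are independent on $\mathcal N$. Choose $e_1,\dots,e_\kappa$ spanning a
complement of the range of $I-K(0)$, and put
\[
 X(s)f=K(s)f-\sum_{j=1}^\kappa\big(L_j(s)f\big)\,e_j .
\]
If $(I-X(0))f=0$, then $f\in\mathcal N$ and all $L_j(0)f=0$, so $f=0$. As $X(0)$ is
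compact, $I-X(0)$ is invertible. The operator $X(s)$ differs from $K(s)$ by a
moderate operator of fixed rank, so Lemmas~\ref{sv} and \ref{res} hold for it too.

By Lemma~\ref{open}, $G$ exists for $s$ near $0$. Let $f(s)\in\cH$ be the boundary
values of one of its rows. The matching functionals vanish on $f(s)$, and the
normalising functionals take the constant values $0$ or $1$. Together with
(\ref{fKf}) this gives $(I-X(s))f(s)=e$, with $e\in\cH$ independent of $s$.
Therefore
\begin{equation}\label{cramer}
 f(s)=\frac{\mathcal D(s)e}{D(s)},\qquad
 D=\det(I-X),\qquad \mathcal D=D\,(I-X)^{-1}.
\end{equation}

The functions $D$ and $\mathcal D$ are holomorphic off $\cE$, and $D(0)\ne0$. Both
$|D|$ and $\|\mathcal D\|$ are at most $\prod_j(1+\mu_j(X))$
\cite[Chapters IV, V]{GK}. By (\ref{svsum}) they are bounded under (\ref{range}) by
$\exp(CR^2\log^3R)$.

Near $s_0\in\cE$ write $X(s)=X_0(s)+F/(s-s_0)$, with $X_0$ holomorphic and $F$ of
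rank $\rho(s_0)$. The determinant and the first minor of $I-X_0-yF$ are polynomials
in $y$ of degree at most $\rho(s_0)$. So $D$ and $\mathcal D$ have poles of order at
most $\rho(s_0)$. By Lemma~\ref{res},
\[
 \sum_{s_0\in\cE,\ |s_0|\le R}\big(\rho(s_0)+1\big)=O(R^2).
\]
Hence the canonical product $B(s)$ of genus two, with a zero of order
$\rho(s_0)+1$ at each $s_0\in\cE$, satisfies $\log|B|\le CR^2\log R$ on $|s|\le R$.

Let $L(s)$ be the functional which evaluates a component of $g_\alpha[f]$, or of its
derivative, at a fixed point of $W_\alpha\setminus\gamma$. It is moderate, with at
most simple poles on $\cE$. Then $BD$ and $BL\mathcal De$ are entire. Since $\cE$ is
a finite union of translates of $\ZZ$ and $\delta$ is small, each interval $[R,R+1]$
with $R$ large contains the radius of a circle about $0$ staying at distance
$\delta$ from $\cE$. By the maximum principle both entire functions are bounded by
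$\exp(CR^2\log^3R)$ on $|s|\le R$. Their quotient $L(s)f(s)$ therefore belongs to
$\cF$.

Formula (\ref{cramer}) continues $f(s)$ meromorphically to $\CC$. By the identity
theorem all the matching and normalising functionals retain their values. So by
(P2) the continued rows solve the Riemann-Hilbert problem whenever $s\notin\cE$ and
$D(s)\ne0$. We have shown that the entries of $G$ and $G'$ at any fixed
$\zeta\notin\gamma$ are in $\cF$. By (\ref{As}) the same holds for $A_s(\zeta)$, if
$\zeta$ is not a pole. The poles of $A_s$ are fixed and of bounded order, so its
coefficients are linear combinations of finitely many such values. The last
assertion of the theorem is part of Proposition~\ref{props}. \qed

\section{The Discrete Painlev\'e Equations}

We now prove Theorem~\ref{main}. In each case we must find an arc satisfying
(\ref{T}). For \dPI\ and \dPII\ we must also show that the interpolation preserves a
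symmetry of the linear system. If an arc is adapted to the inverse of the desired
Schlesinger transformation, it serves equally well after replacing $s$ by $-s$.

\subsection{The equation \dPI}
We use the Lax pair of \cite{FIK}, in the form
\begin{equation}\label{Lax1}
\begin{gathered}
 A(\zeta;z,v,u)=\begin{pmatrix}-u\zeta&u\zeta^2+z-uv\\
       -\zeta^2-u-v+t&\zeta^3+(u-t)\zeta\end{pmatrix},\\
 M=\begin{pmatrix}\zeta&-u\\1&0\end{pmatrix}.
\end{gathered}
\end{equation}
The only pole is at $\infty$. It is of type (I), with formal solution
\begin{equation}\label{formal1}
 \big(I+O(\zeta^{-1})\big)\diag\big(\zeta^z,\ \zeta^{-z}e^{U(\zeta)}\big),
 \qquad U=\tfrac14\zeta^4-\tfrac12t\zeta^2 .
\end{equation}
Multiplying out shows that $M'+MA(\zeta;z,v,u)=A(\zeta;z+1,u,u_+)M$ precisely when
$u(u_++u+v-t)=z$. For $u\ne0$, $M$ is the Schlesinger multiplier with $a=b=\infty$
which takes $z$ to $z+1$ in (\ref{formal1}). With $\sigma=\diag(1,-1)$ we have
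$A(-\zeta)=-\sigma A(\zeta)\sigma$. Hence $\iota y(\zeta)=\sigma y(-\zeta)$ is an
involution on the space of solutions. It acts on $y(0)$ by $\sigma$, so it has
exactly two eigenlines.

Start from $A=A(\zeta;z_0,u_{-1},u_0)$. Let $\mathcal L_k$, $k\in\ZZ/8\ZZ$, be the
line of solutions recessive in the direction $\arg\zeta=k\pi/4$. Then
$\mathcal L_k\ne\mathcal L_{k+1}$ and $\iota\mathcal L_k=\mathcal L_{k+4}$. Take for
$\gamma$ the straight line through $0$ in the direction $k\pi/4$. Then
$V_a=\mathcal L_k$ and $V_b=\mathcal L_{k+4}$, so (\ref{T}) fails only if
$\mathcal L_k$ is an eigenline of $\iota$.

Suppose this happened for all $k$. The $\mathcal L_k$ would then alternate between
the two eigenlines. A solution in $\mathcal L_0$ would have the asymptotics of the
first column of (\ref{formal1}) in all directions, and so be a polynomial of degree
$z_0$. A solution in $\mathcal L_1$ would be $e^U$ times a polynomial of degree
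$-z_0$. Thus $z_0=0$ and $(1,0)^{\rm T}$ is a solution, which is impossible since
$A_{21}\ne0$. So one of the four lines satisfies (\ref{T}), and we apply
Theorem~\ref{general} to it, with the sign of $s$ chosen so that $z=z_0+s$.

The map $\zeta\mapsto-\zeta$ reverses $\gamma$ and exchanges its sides, and
$\sigma P(-\zeta)\sigma=I-P(\zeta)$. Therefore $\omega(\zeta)\sigma G(-\zeta)\sigma$
has the jump (\ref{jump}), with $\omega$ as in the proof of
Proposition~\ref{props}. It also satisfies the condition at $\infty$, because the
formal series in (\ref{formal1}) is invariant under the symmetry. By uniqueness it
is a constant matrix times $G$. Hence $A_s(-\zeta)=-SA_s(\zeta)S^{-1}$ for a
constant matrix $S$.

By Proposition~\ref{props}, $A_s$ is a cubic polynomial in $\zeta$ of formal type
(\ref{formal1}) with $z=z_0+s$. Let $s$ be small. Conjugate $A_s$ so that its
$\zeta^3$ coefficient is $\diag(0,1)$ and the $21$ entry of its $\zeta^2$
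coefficient is $-1$. The symmetry of these two coefficients forces $S$ to be a
multiple of $\sigma$. So
\[
 A_s=\begin{pmatrix}a_1\zeta&u\zeta^2+b_0\\
     -\zeta^2-u-v+t&\zeta^3+a_2\zeta\end{pmatrix}
\]
for some $a_1,a_2,b_0,u,v$. The formal type gives $a_1+a_2=-t$ from the trace, and
$a_1=-u$, $b_0+uv=z$ from the first column. Thus $A_s$ is conjugate to
$A(\zeta;z,v(z),u(z))$.

The functions $v(z),u(z)$ are rational in the coefficients of $A_s$. They therefore
belong to $\cF$, and the conjugacy persists for all $s$ outside a discrete set. As
$u(z_0)=u_0\ne0$, the multiplier in (\ref{Lax1}) is invertible for generic $z$.
Since $A_{s+1}$ is the Schlesinger transform of $A_s$, we get $v(z+1)=u(z)$ and
(\ref{dP1}). This proves existence in (i).

There are no rational solutions. Indeed if $u\sim\beta z^k$ at infinity, only the
left side of (\ref{dP1}) is unbounded when $k\ge1$, and only the right side when
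$k\le0$.

\subsection{The equation \dPII}
We use a form of the Lax pair of \cite{JBH} adapted to orthogonal polynomials on the
circle. Put
\begin{equation}\label{Lax2}
\begin{gathered}
 \zeta A(\zeta;z,r,r_+)=\begin{pmatrix}\alpha(\zeta)&\beta(\zeta)\\
     -\beta(1/\zeta)&-\alpha(\zeta)\end{pmatrix},\qquad
 M=\begin{pmatrix}\zeta&r_+\\r_+\zeta&1\end{pmatrix},\\
 \alpha=\frac t2\Big(\zeta+\frac1\zeta\Big)+\frac z2-trr_+,\qquad
 \beta=t\Big(r_+-\frac r\zeta\Big)+\frac c{\zeta-1}.
\end{gathered}
\end{equation}
For $r_+^2\ne1$, a direct calculation shows that the gauge transformation by
$\zeta^{-1/2}M$ takes $A(\zeta;z,r,r_+)$ to $A(\zeta;z+1,r_+,r_{++})$, where
\[
 t(r_{++}+r)(1-r_+^2)=c-(z+1)r_+ .
\]
The poles $0$ and $\infty$ are of type (I), and the exponents at $1$ are $\pm c$. The
formal solutions at $\infty$ have leading terms
\begin{equation}\label{formal2}
 e^{t\zeta/2}\zeta^{z/2}(1,r)^{\rm T},\qquad
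 e^{-t\zeta/2}\zeta^{-z/2}(0,1)^{\rm T}.
\end{equation}
Those at $0$ follow from the symmetry $\iota y(\zeta)=\sigma_1y(1/\zeta)$, where
$\sigma_1=\left(\begin{smallmatrix}0&1\\1&0\end{smallmatrix}\right)$. The matrix $M$
is a Schlesinger multiplier with $a=0$ and $b=\infty$. It multiplies by $\zeta$ the
solution containing $e^{-t/2\zeta}$ at $0$, and the solution containing
$e^{t\zeta/2}$ at $\infty$.

Start from $A=A(\zeta;z_0,r_0,r_1)$. For $k\in\ZZ$ let $\gamma_k$ be the arc
$\zeta=-\exp(\tau+i\varphi_k(\tau))$, $\tau\in\RR$. Here $\varphi_k$ is odd, and is
equal to $k\pi-\arg t$ for large $\tau$. This arc is reversed by
$\zeta\mapsto1/\zeta$, and meets the unit circle only at $-1$. Let $\mathcal L_k$ be
the line of solutions near $-1$ which are recessive at $\infty$ along $\gamma_k$.
Then $V_b=\mathcal L_k$ and $V_a=\iota\mathcal L_k$, while
$\mathcal L_k\ne\mathcal L_{k+1}$.

If (\ref{T}) failed for all $k$, the $\mathcal L_k$ would alternate between the two
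eigenlines of $\iota$. The Stokes multipliers at $\infty$ would vanish, and
$\mathcal L_0$ would be invariant under the monodromy about $\infty$, with eigenvalue
$e^{\pm\pi iz_0}$. By symmetry it would be invariant under the monodromy about $0$,
with the same eigenvalue. It would then be invariant under the monodromy about $1$,
whose eigenvalues are $e^{\pm2\pi ic}$. The product of the three eigenvalues is $1$,
so $z_0+c$ or $z_0-c$ would be an integer. This is excluded, and we apply
Theorem~\ref{general} to a suitable $\gamma_k$, with $\zeta_*=1$.

As before, $\zeta^s\sigma_1G(1/\zeta)\sigma_1$ solves the same Riemann-Hilbert problem
as $G$, and so equals $G$. Put $\mathcal A=\zeta A_s-\frac12sI$. It is traceless,
satisfies $\mathcal A(1/\zeta)=-\sigma_1\mathcal A(\zeta)\sigma_1$, and has formal
type (\ref{formal2}) with $z=z_0+s$. Since $G(1)=I$, its residue at $1$ is
$c\sigma_1$. Therefore
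\[
 \mathcal A=\mathcal A_1\zeta-\sigma_1\mathcal A_1\sigma_1\zeta^{-1}
  +\begin{pmatrix}a_0&b_0\\-b_0&-a_0\end{pmatrix}
  +\frac c2\,\frac{\zeta+1}{\zeta-1}\,\sigma_1 .
\]
For small $s$, a conjugation by $I+\rho\sigma_1$ preserves this form and makes
$(0,1)^{\rm T}$ the eigenvector of $\mathcal A_1$ for the eigenvalue $-t/2$. Define
$r,r_+$ by $(\mathcal A_1)_{21}=tr$ and $b_0=tr_+-c/2$. The exponent in
(\ref{formal2}) then gives $a_0=z/2-trr_+$, so that $\mathcal A$ has the form
(\ref{Lax2}).

Again $r(z)$ and $r_+(z)$ are rational in the coefficients of $A_s$, and so lie in
$\cF$. Since $r_+(z_0)^2\ne1$, the Schlesinger recurrence gives $r_+(z)=r(z+1)$ and
(\ref{dP2}). This proves existence in (ii).

Comparison of degrees in (\ref{dP2}) shows that a rational solution vanishes at
infinity. Its Laurent series there is then determined recursively by the equation.
So there is at most one rational solution.

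\subsection{The equation \dPV}
Let (\ref{sys}) be the rank two Fuchsian system with poles $0,1,t,\infty$ attached to
the sixth Painlev\'e equation. We use the following known facts.
\begin{itemize}
\item The Hamiltonian variables $(q,p)$ are birational coordinates for the conjugacy
class of $A$. Up to sign and an integer, the differences of the exponents at
$0,1,t,\infty$ are $\alpha_4,\alpha_3,\alpha_0,\alpha_1$. The B\"acklund
transformation which increases $\alpha_1$ and $\alpha_4$ by one is a Schlesinger
transformation with $a=0$, $b=\infty$, $m=1$ \cite{JM,IIS}.
\item In the variables $(f,g)$ of \cite[Section 5]{FW}, which are birational in
$(q,p)$, this transformation is (\ref{dP5}).
\item The systems with reducible monodromy lie on finitely many curves in the
$(q,p)$ plane, the Riccati loci \cite{IIS}.
\end{itemize}

Thus almost all $(f_0,g_0)$ correspond to a system with irreducible monodromy, at
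which these changes of variable are regular. By the assumption on $z_0$, its poles
$0$ and $\infty$ are of type (F). Take two arcs from $0$ to $\infty$, disjoint except
for their ends, which together separate $1$ from $t$. Suppose that $V_a=V_b$ along
both. This line is then invariant under the monodromy about $0$, about $\infty$, and
along the loop formed by the two arcs. These generate the monodromy group, contrary
to irreducibility. So (\ref{T}) holds for one of the arcs. Theorem~\ref{general} then
gives the solution in (iii), as $f$ and $g$ are rational in $s$ and the coefficients
of $A_s$.

It remains to show that almost all of these solutions are transcendental. For each
$k$, the initial data lying on a rational solution of degree at most $k$ form a
constructible set. Almost all initial data have a well defined forward orbit, and
then lie on at most one rational solution. If one of the constructible sets were
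dense, the rational solution would thus depend rationally on $(f_0,g_0)$. The
iterates of (\ref{dP5}) would then have bounded degree. But they act on the Picard
lattice by a translation of infinite order, and their degrees are unbounded
\cite{Sa,Ta}. Hence each of these sets has measure zero. This completes the proof of
Theorem~\ref{main}. \qed

\subsection{The other additive equations}
The following criterion makes Theorem~\ref{general} available for the remaining
surfaces.

\begin{proposition}\label{other}
\begin{enumerate}
\item[(a)] Let $a\ne b$ be of type {\rm(F)}, with distinct exponents at $b$. For every
arc $\gamma$ and every $I_a$, there is a choice of $I_b$ for which $(\ref{T})$ holds.
\item[(b)] Let $n=2$, and let $a$ be a pole of type {\rm(I)} with a non-zero Stokes
multiplier. Then $(\ref{T})$ holds on a loop at $a$, for the shift $E=\diag(1,-1)$ or
for its inverse.
\end{enumerate}
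\end{proposition}

\begin{proof}
(a) Express a basis of $V_a$ in terms of the local solutions at $b$. Some $m\times m$
minor is non-zero, and we take its indices for $I_b$.

(b) Let $\mathcal L_k$ be the recessive lines in successive sectors. A non-zero
Stokes multiplier means that $\mathcal L_k\ne\mathcal L_{k+2}$ for some $k$. Take a
loop which leaves $a$ in sector $k$, follows a small circular arc, and returns in
sector $k+2$.
\end{proof}

\begin{remark}
Nine of the additive surfaces in \cite{Sa} carry discrete dynamics. The type
$D_4^{(1)}$ has been treated above. The equations of types $A_2^{(1)*}$,
$A_1^{(1)*}$ and $A_0^{(1)**}$ arise from Fuchsian systems with three poles, of ranks
$3$, $4$ and $6$. In each case one pole has distinct exponents \cite{Bo,DST}, so part
(a) applies. The types $D_5^{(1)},D_6^{(1)},D_7^{(1)},E_6^{(1)},E_7^{(1)}$ arise from
rank two systems having a pole of type (I) \cite{JM,PS}, so part (b) applies. Thus on
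each of the nine surfaces Theorem~\ref{general} provides solutions in $\cF$ for at
least one translation. We make no claim about arbitrary composite translations.
\end{remark}

\section{Applications}

\subsection{Averages over $U(N)$ and the Ising model}
Let $w$ be a regular semi-classical weight in the sense of \cite{FW}, with any number
of singular points. Assume that $w\sim\zeta^{\rho_0}$ at $0$ and
$w\sim\zeta^{\rho_\infty}$ at $\infty$, up to constants, with
$\rho_0,\rho_\infty\notin\ZZ$. Assume also that $I_N\ne0$ for all $N$.

We recall from \cite[Sections 2, 3]{FW} the orthogonal polynomials $\phi_N$, their
reciprocals $\phi_N^*$, and the associated functions $\epsilon_N,\epsilon_N^*$. The
latter are Cauchy integrals, defined both inside and outside the unit circle. The
matrix
\[
 Y_N=\begin{pmatrix}\phi_N&\epsilon_N/w\\ \phi^*_N&-\epsilon^*_N/w\end{pmatrix},
 \qquad \det Y_N=-\frac{2\zeta^N}{w},
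\]
solves a rational system $Y_N'=A^{(N)}Y_N$. Moreover $Y_{N+1}=M_NY_N$, with $M_N$
linear in $\zeta$ and $\det M_N=\zeta$. The compatibility of these two equations is
the system of $N$-recurrences. For $N\ge1$ the columns of $Y_N$ have, up to constant
factors, the leading terms
\begin{equation}\label{lead}
 \binom{r_N}{1},\ \ \zeta^{N-\rho_0}\binom10\quad\text{at }0,\qquad
 \zeta^N\binom1{\bar r_N},\ \ \zeta^{-\rho_\infty}\binom01\quad\text{at }\infty .
\end{equation}
Here the reflection coefficients satisfy $1-r_N\bar r_N=I_{N+1}I_{N-1}/I_N^2$.

\begin{corollary}
There is a family of systems $A^{(z)}$, with coefficients in $\cF$, which satisfies the
same Schlesinger recurrence for complex $z$ and is conjugate to $A^{(N)}$ at each
integer $z=N\ge1$. In particular $I_{N+1}I_{N-1}/I_N^2$ is the value at $z=N$ of a
rational function of this solution, and this function belongs to $\cF$.
\end{corollary}

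\begin{proof}
By (\ref{lead}) the poles $0$ and $\infty$ are of type (F), and $M_N$ is a Schlesinger
multiplier with $a=0$, $b=\infty$, $m=1$. Let $\gamma$ be a ray avoiding the other
singular points and crossing the unit circle where $w\ne0$. Then $V_a$ and $V_b$ are
spanned by the second column of $Y_1$, taken inside and outside the circle
respectively. By the Plemelj formula these two solutions differ by twice the first
column. Since $\det Y_1\ne0$, condition (\ref{T}) holds.

Apply Theorem~\ref{general} to $A^{(1)}$, with $z=1+s$. At a positive integer $s$ the
Riemann-Hilbert problem is solved by the normalised product $M_s\cdots M_1$. By
Lemma~\ref{open} and uniqueness, $A_s$ is regular there and conjugate to $A^{(1+s)}$.
Finally $r_N\bar r_N$ is a cross-ratio of the four lines in (\ref{lead}), which are
the eigenlines of the residues at $0$ and $\infty$. It is therefore a rational
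function of the coefficients and the exponents.
\end{proof}

For example, below the critical temperature the diagonal correlation
$\langle\sigma_{0,0}\sigma_{N,N}\rangle$ of the square lattice Ising model is the
average (\ref{avg}) for a weight proportional to
$\zeta^{1/2}(1+\zeta)^{-1/2}(1+k^{-2}\zeta)^{1/2}$ \cite[Section 6]{FW}. Here
$\rho_0=\rho_\infty=\frac12$ and the correlations are positive, so the corollary
applies. The recurrence for these correlations thus extends to complex separation,
with a solution of order at most two.

\subsection{Continuous deformations}
The argument of Section 3 also controls the deformations of Jimbo, Miwa and Ueno
\cite{JMU} in the lower irregular times.

\begin{theorem}\label{cont}
Let $a$ be a pole of $(\ref{sys})$ of type {\rm(I)} and order $d+1$. Let $1\le j<d$,
and let $\Delta$ be a constant diagonal matrix. Deform $T$ to $T+sx^{-j}\Delta$,
keeping all the monodromy data fixed, and normalise the solution to be independent of
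$s$ at $\zeta_*$. Then the coefficients of the deformed system are meromorphic
functions of $s$ of order at most $2d/(d-j)$.
\end{theorem}

\begin{proof}
The quotient $G=Y(\zeta,s)Y(\zeta,0)^{-1}$ is characterised by the Riemann-Hilbert
problem of Section 2, with $\gamma$ replaced by the single point $a$ and with
$\Phi=e^{sx^{-j}\Delta}H^{-1}$. The set $\cE$ is empty, and $\exp(sx^{-j}\tr\Delta)$
takes the place of $\omega^m$. The jumps of $h$ are now given by
$N=e^{sx^{-j}\Delta}N_le^{-sx^{-j}\Delta}$. Since
\[
 CR\,y^j-c_1y^d\le C'R^{d/(d-j)},\qquad y\ge1,
\]
the bound (\ref{Nbound}) holds with $\Lambda=R^{d/(d-j)}$. All conversion matrices are
moderate for this $\Lambda$. Lemma~\ref{open} and Section 3 then apply unchanged, and
give a characteristic $O(\Lambda^2\log\Lambda)$.
\end{proof}

\begin{remark}
For the second and fourth Painlev\'e equations $(d,j)=(3,1)$ and $(2,1)$. We recover
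the known sharp bounds $3$ and $4$ on the order of their solutions; see \cite{GLS}. So
the exponent $2$ in the estimate $\Lambda^2\log\Lambda$ of Section 3 cannot be lowered
in general. The member of order $2\nu$ of the second Painlev\'e hierarchy is a
deformation with $(d,j)=(2\nu+1,1)$, and the square of its solution is a
conjugation-invariant rational function of the coefficients \cite{MM}. Its solutions
therefore have order at most $2+1/\nu$.
\end{remark}

\end{document}
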